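\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\CV}{CV}
\newcommand{\res}{\mathbin{\llcorner}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Identifying critical values of smooth functions}
\author{Claude}
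\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the converse problem for the Morse-Sard theorem for real-valued functions of several variables. For every $m\geq 2$ and every real $s>1$, we give an explicit test that decides whether a compact set is the \emph{set of critical values} of a $C^s$ function on a closed $m$-manifold. The test resembles the \emph{density-normalized Jones functions} that Badger, Li, and Zimmerman, following Badger and Schul, use to detect rectifiable curves. It rests on a traveling salesman type theorem that characterizes the metric spaces that are \emph{$s$-H\"older images of compact subsets of $\RR^m$}. We also identify the part of an arbitrary measure that is carried by such images. At the endpoint $s=1$, we obtain a sharp density condition for $m$-rectifiability of measures in any complete metric space.
\end{abstract}

\maketitle
\tableofcontents

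\section{Introduction}

The Morse-Sard theorem \cite{Morse,Sard} says that a sufficiently smooth function has few critical values. It does not say which small sets occur. In this paper, we answer that question for functions of two or more variables. Our answer is related to a different part of geometric measure theory, the \emph{identification problem} \cite{ident}, which asks for pointwise tests that locate the part of a measure carried by a given family of sets. Badger, Li, and Zimmerman \cite{BLZ} solved this problem for rectifiable curves in Carnot groups, and we prove a theorem of the same form for the family of sets of critical values.

Throughout, $m\geq 2$ is an integer. When $s$ is an integer, $C^s$ has its usual meaning. Otherwise, it is the class of $C^{\lfloor s\rfloor}$ maps whose top order derivatives are locally H\"older continuous with exponent $s-\lfloor s\rfloor$. For a map $f$ from an $m$-manifold to $\RR^n$, put
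$$\CV(f):=\{f(x):Df(x)=0\}.$$
This is the set of all critical values of $f$ when $n=1$ and the set of critical values of rank zero when $n\geq 2$.

Suppose that $f$ is a real-valued $C^s$ function on a compact $m$-manifold. The set $\CV(f)$ may contain an interval if $s<m$, a phenomenon discovered by Whitney \cite{Whitney}, but it is Lebesgue null if $s\geq m$ (also see \cite{Bates}). Yomdin \cite{Yomdin} showed that a much stronger restriction holds: the upper box dimension of $\CV(f)$ is at most $m/s$. In the other direction, compact sets of upper box dimension less than $m/s$ consist of critical values of some $C^s$ function; see \cite{Yomdin,YC} and compare \cite{BK}. For functions of one variable, Bates and Norton \cite{BN} found the exact condition. A compact set $Y\subset\RR$ consists of critical values of a $C^s$ function on a compact interval precisely when $Y$ is null and $\sum_I|I|^{1/s}<\infty$, where $I$ runs over the \emph{gaps} of $Y$, i.e.~the bounded components of $\RR\setminus Y$. As far as we know, no exact condition has been found for any $m\geq 2$ and $1<s<\infty$. Our main result supplies one in every case.

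\begin{theorem}\label{t-main}
Let $M$ be a closed smooth manifold of dimension $m\geq 2$, let $n\geq 1$, and let $s>1$. For any nonempty compact set $Y\subset[0,1)^n$, the following are equivalent:
\begin{enumerate}
\item $Y=\CV(f)$ for some $C^s$ map $f:M\rightarrow\RR^n$;
\item $Y$ is an $s$-H\"older image of a compact subset of $\RR^m$;
\item there is a Borel probability measure $\mu$ on $Y$ such that $\sup_{y\in Y}J_s(\mu,y)<\infty$;
\item $L_s(Y)<\infty$.
\end{enumerate}
\end{theorem}

Let us explain the terms. The requirement $Y\subset[0,1)^n$ is only a normalization. A map $f$ from $A\subset\RR^m$ to a metric space $(X,d)$ is \emph{$s$-H\"older} with constant $H$ if $d(f(a),f(b))\leq H|a-b|^s$ for all $a,b\in A$. For a Borel measure $\mu$ on $X$, we define the \emph{Jones function}
\begin{equation}\label{J-def}
J_s(\mu,y):=\int_0^1\frac{dr}{\mu(B(y,r^s))^{1/m}}\in[0,\infty]\quad\text{for all }y\in X,
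\end{equation}
where $B(y,t)$ denotes a closed ball. The number $L_s(Y)$ is a nested radical, which can be read off from the half-open dyadic cubes $Q\subset[0,1)^n$ that meet $Y$. Fix a depth $N$, put $L^N(Q)=(\side Q)^{1/s}$ when $\side Q=2^{-N}$, and work upwards using the rule
\begin{equation}\label{L-def}
L^N(Q):=(\side Q)^{1/s}+\Big(\sum_{R}L^N(R)^m\Big)^{1/m},
\end{equation}
where $R$ runs over the children of $Q$ that meet $Y$. Then $L_s(Y):=\lim_{N\rightarrow\infty}L^N([0,1)^n)$.

The tests are easy to run on examples. They also show that the data used in earlier work, gap lengths and covering numbers, cannot decide the problem.

\begin{corollary}\label{c-cantor}
Let $M$ and $s$ be as in Theorem \ref{t-main}.
\begin{enumerate}
\item Let $\ell_0=1$ and $0<\ell_{j+1}<\ell_j/2$. The symmetric Cantor set whose $j$-th generation consists of $2^j$ intervals of length $\ell_j$ is the set of critical values of a $C^s$ function on $M$ if and only if $\sum_j 2^{j/m}\ell_j^{1/s}<\infty$.
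\item If $s>m$, then there are compact null sets $Y,Y'\subset\RR$ with the same gap lengths (counted with multiplicity) and with comparable covering numbers at all scales, such that $Y'$ is the set of critical values of a $C^s$ function on $M$ and $Y$ is not. Moreover, the gaps satisfy $\sum_I|I|^{m/s}<\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
When $s$ is an integer, our proof that (1) implies (2) in Theorem \ref{t-main} only uses $f\in C^{s-1,1}$. Hence the classes $C^{s-1,1}$ and $C^s$ have the same sets of critical values.
\end{remark}

Behind Theorem \ref{t-main} lies a traveling salesman type theorem, valid in every metric space, in which the parameter domain is $m$-dimensional. For a metric space $(Y,d)$ and $s\geq 1$, let $\lambda_s(Y)$ be the infimum of all $\ell>0$ for which there is a map
\begin{equation}\label{lambda-def}
g:Y\rightarrow[0,\ell]^m\quad\text{with}\quad |g(y)-g(y')|^s\geq d(y,y')\quad\text{for all }y,y'\in Y.
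\end{equation}
Thus, $\lambda_s(Y)$ measures how large a cube is needed to parameterize $Y$ by the $s$-H\"older map $g^{-1}$. When $Y$ is compact, also put
$$\gamma_s(Y):=\inf_\mu\,\sup_{y\in Y}\int_0^{(\diam Y)^{1/s}}\frac{dr}{\mu(B(y,r^s))^{1/m}},$$
where $\mu$ runs over the Borel probability measures on $Y$.

\begin{theorem}\label{t-tst}
Let $Y$ be a nonempty compact metric space.
\begin{enumerate}
\item If $s\geq 1$, then $\lambda_s(Y)\leq C(m)\,\gamma_s(Y)$.
\item If $s>1$, then $\gamma_s(Y)\leq C(m,s)\,\lambda_s(Y)$.
\end{enumerate}
\end{theorem}

Balka and Keleti \cite{BK} asked which compact metric spaces are Lipschitz or H\"older images of subsets of a given space. They characterized H\"older images of compact subsets of $\RR$. For subsets of $\RR^m$, their results show that upper box dimension less than $m/s$ is sufficient. Badger and Schul \cite{BS-square} gave a sufficient condition that reaches some sets of the critical dimension. For $s=1$, it reads $\sum_j D_j\prod_{i\leq j}\lceil N_i^{1/m}\rceil<\infty$, where $D_j$ and $N_j$ are the largest diameter and the largest number of children in the $j$-th generation of a tree of sets. Both conditions imply the entropy condition in Corollary \ref{c-entropy} below. An example of Alberti and Cs\"ornyei, reported in \cite{BS-square}, had already indicated that $m$-th roots are unavoidable.

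We also solve the corresponding identification problem. Let $\cN_s$ be the family of $s$-H\"older images in $X$ of compact subsets of $\RR^m$. Every $\sigma$-finite Borel measure on $X$ splits uniquely into a part $\mu_{\cN_s}$ carried by $\cN_s$ and a part $\mu_{\cN_s}^\perp$ singular to $\cN_s$ (see \S\ref{ss:ident}).

\begin{theorem}\label{t-ident}
Let $\mu$ be a Borel measure on a complete metric space $X$ that is finite on bounded sets. If $s\geq 1$, then countably many sets in $\cN_s$ cover $\{y\in X:J_s(\mu,y)<\infty\}$. If $s>1$, then
$$\mu_{\cN_s}=\mu\res\{y\in X:J_s(\mu,y)<\infty\},\qquad \mu_{\cN_s}^\perp=\mu\res\{y\in X:J_s(\mu,y)=\infty\}.$$
\end{theorem}

For $X=\RR^n$ and $s>1$, this identifies the part of a measure that is carried by sets of the form $\CV(f)$ with $f\in C^s$. Measures carried by $\cN_1$ are called \emph{$m$-rectifiable} in the sense of Federer, and measures singular to $\cN_1$ are called \emph{purely $m$-unrectifiable}. Call a metric space a \emph{snowflake} if its metric is bi-Lipschitz equivalent to $d^{1/s}$ for some metric $d$ and some $s>1$. Examples include ultrametric spaces, the von Koch curve, and the vertical axis of the Heisenberg group.

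\begin{corollary}\label{c-rect}
Let $\mu$ and $X$ be as in Theorem \ref{t-ident}. The restriction of $\mu$ to
$$\Big\{y\in X:\int_0^1\mu(B(y,r))^{-1/m}\,dr<\infty\Big\}$$
is $m$-rectifiable. If $X$ is a snowflake, then the rest of $\mu$ is purely $m$-unrectifiable.
\end{corollary}

The first assertion is the $m$-dimensional form of a theorem of Badger and Schul \cite{BS-two} about curves. It is sharp even in Euclidean space (see Remark \ref{r-sharp}). For earlier sufficient conditions and constructions of singular $m$-rectifiable measures, see \cite{MM,BV,BS-square,Badger-endpoint}.

We now compare our proof with \cite{BLZ} and its Euclidean predecessor \cite{BS-char}. In those papers, a single sum over scales, of the form $\sum_Q b(Q)\chi_Q/\mu(Q)$, governs both directions of the theorem. Where the sum is bounded, one extracts a tree with summable weights and a sequence of non-nested point clouds, and an algorithm turns these into a curve. Conversely, the sum is integrable on every curve, and the proof charges error terms to Whitney cubes. Our proof has a similar outline, but we divide by the $m$-th root of the mass. No flatness coefficients appear in \eqref{J-def}, because an $s$-H\"older map with $s>1$ is constant on line segments and so cannot take advantage of flatness.

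Three new difficulties arise. The first is in the algorithm. Intervals can be laid end to end without waste, but packing cubes into a cube wastes a fixed proportion of the volume. At the critical dimension, we cannot afford that loss in every generation. In \S\ref{s-pack}, we replace cubes by a class of regions that can be divided in any proportion with no waste at all. The second difficulty is that there is no known traveling salesman theorem from which to deduce the integrability of $J_s$. We use a weighted isoperimetric inequality to charge \emph{every} term to Whitney cubes in the parameter domain. The third is that a $C^s$ map need not be $s$-H\"older on its critical set when $s>2$. We deal with this by reparameterizing the offending parts of the critical set.

Several ideas are borrowed. A measure for which an integral like \eqref{J-def} is bounded is known in probability as a \emph{majorizing measure}. The radii used in \S\ref{s-suff} come from work of Talagrand \cite{Talagrand} and Bednorz \cite{Bednorz} on that subject, where fixed point arguments like the one in \S\ref{s-proofs} are also known (see \cite{MN}). Recursions of the type \eqref{L-def} appear as Brunn-Minkowski lower bounds for embeddings of ultrametrics in \cite{BCIS,dBOS}. Sums of nested bump functions, used in \S\ref{s-main}, are the classical way to produce critical values (cf.~\cite{Yomdin,BN}).

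Two related problems are not settled here. Theorem \ref{t-tst}(2) is false when $s=1$, as $Y=[0,1]^m$ shows, and we do not characterize $m$-rectifiable measures in $\RR^n$. We also do not treat critical values of positive rank.

The paper is laid out as follows. Background material is in \S\ref{s-prelim} and the packing algorithm is in \S\ref{s-pack}. We build parameterizations from bounds on $J_s$ in \S\ref{s-suff} and prove the converse estimate in \S\ref{s-necc}. These are combined in \S\ref{s-proofs} to prove Theorems \ref{t-tst} and \ref{t-ident}. Smooth maps enter in \S\ref{s-crit}, and Theorem \ref{t-main} is proved in \S\ref{s-main}. The examples are in \S\ref{s-examples}.

\section{Preliminaries}\label{s-prelim}

\subsection{Conventions}
We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ depending at most on $m$, $n$, and $s$. Further dependence is shown by subscripts, and $a\sim b$ means $a\lesssim b\lesssim a$. Lebesgue measure is denoted by $|\cdot|$. All cubes are axis-parallel. We abbreviate
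$$p:=1-\frac1m\in[\tfrac12,1).$$

\subsection{Decomposition of measures}\label{ss:ident}
Let $\cN$ be a family of Borel sets in a metric space $X$. A Borel measure is \emph{carried by} $\cN$ if it vanishes outside a countable union of sets in $\cN$. It is \emph{singular to} $\cN$ if it vanishes on each set in $\cN$. A $\sigma$-finite measure is in exactly one way the sum of a measure of the first kind and a measure of the second kind \cite[Proposition 1.3]{ident}. If $\mu$ is finite on bounded sets, then $y\mapsto\mu(B(y,t))$ is upper semicontinuous. By Fatou's lemma, $J_s(\mu,\cdot)$ is lower semicontinuous, and hence Borel.

\subsection{H\"older images}
If $s\geq 1$, then $d^{1/s}$ is a metric. The quantities $\lambda_s$, $\gamma_s$, and $J_s$ for $d$ agree with $\lambda_1$, $\gamma_1$, and $J_1$ for $d^{1/s}$. We use this observation freely.

\begin{lemma}\label{l-basic}
Let $E$ be a nonempty subset of a metric space $X$ and let $s\geq 1$.
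\begin{enumerate}
\item $\lambda_s(E)=\sup\{\lambda_s(F):F\subset E\text{ is finite}\}$.
\item If $E\subset f(A)$, where $A\subset[0,\ell]^m$ and $f$ is $s$-H\"older with constant $H>0$, then $\lambda_s(E)\leq H^{1/s}\ell$.
\item If $X$ is complete and $\lambda_s(E)<\ell$, then $\overline{E}=f(A)$ for a compact set $A\subset[0,\ell]^m$ and a map $f$ that is $s$-H\"older with constant $1$.
\item A finite union of sets with $\lambda_s<\infty$ has $\lambda_s<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each inequality in \eqref{lambda-def} defines a closed subset of the compact product space $([0,\ell]^m)^E$, so (1) follows from the finite intersection property. For (2), choose a right inverse of $f$ on $E$ and multiply it by $H^{1/s}$. For (3), extend $g^{-1}$ by continuity to $A=\overline{g(E)}$. For (4), note that the union is bounded and place the cubes far apart.
\end{proof}

\subsection{Weighted trees}
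A \emph{weighted tree} $\cT$ is a rooted tree in which each vertex $v$ has finitely many children and a weight $r(v)\geq 0$. A vertex without children is \emph{terminal}. If $\cT$ is finite, define
\begin{equation}\label{recursion}
L(v):=r(v)+\Big(\sum_{w\text{ child of }v}L(w)^m\Big)^{1/m}
\end{equation}
and let $L(\cT)$ be the value at the root. If $\cT$ is infinite, let $L(v)$ be the increasing limit of the values obtained by cutting off $\cT$ after $N$ generations. Then \eqref{recursion} still holds.

\begin{lemma}\label{l-dual}
If $\cT$ is a finite weighted tree, then
$$L(\cT)=\max_\nu\sum_{v\in\cT}r(v)\,\nu(v)^p,$$
where $\nu$ runs over the probability measures on the terminal vertices and $\nu(v)$ is the mass of the terminal vertices equal to or descended from $v$.
\end{lemma}

\begin{proof}
We use induction on the height. Suppose that the children $w$ of the root $o$ are given masses $q_w\geq 0$ with $\sum_w q_w=1$. By the induction hypothesis and homogeneity, the largest possible value of the sum is $r(o)+\sum_w L(w)q_w^p$. By H\"older's inequality and its case of equality, the maximum of this expression over $(q_w)$ is $r(o)+(\sum_w L(w)^m)^{1/m}$.
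\end{proof}

\subsection{A weighted isoperimetric inequality}
For a finite Borel measure $\sigma$ on $\RR^m$, let $\cM\sigma(x)$ be the supremum of $\sigma(B)/|B|$ over all open balls $B$ containing $x$. The weak type bound $|\{\cM\sigma>t\}|\lesssim\sigma(\RR^m)/t$ and the fact that $p<1$ give Kolmogorov's inequality:
\begin{equation}\label{kolmogorov}
\int_S(\cM\sigma)^p\,dx\lesssim|S|^{1/m}\sigma(\RR^m)^p\quad\text{for all Borel sets }S\subset\RR^m.
\end{equation}
The next estimate is known; see \cite{MZ,PR} for inequalities of this type. We include the short proof, which is Gustin's boxing argument \cite{Gustin}.

\begin{lemma}\label{l-iso}
If $u:\RR^m\rightarrow\RR$ is Lipschitz and has compact support, then
$$\sigma(\{u\geq 1\})^p\lesssim\int|\nabla u|\,(\cM\sigma)^p\,dx.$$
\end{lemma}

\begin{proof}
For almost every $t\in(0,1)$, the bounded open set $U_t=\{u>t\}$ has finite perimeter. Let $P_t$ be its perimeter measure. If $u(x)\geq 1$, then the proportion of $B(x,r)$ occupied by $U_t$ is continuous in $r$, equals $1$ for small $r$, and tends to $0$ as $r\rightarrow\infty$. Hence it equals $1/2$ for some open ball $B$ centered at $x$. The relative isoperimetric inequality \cite[\S5.6]{EG} gives $P_t(B)\gtrsim|B|^p$. By compactness and Vitali's covering lemma, there are finitely many disjoint balls $B_i$ of this kind whose triples cover $\{u\geq 1\}$. Therefore,
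$$\sigma(\{u\geq 1\})^p\leq\sum_i\sigma(3B_i)^p\lesssim\sum_i|B_i|^p\inf_{B_i}(\cM\sigma)^p\lesssim\int(\cM\sigma)^p\,dP_t.$$
Now integrate over $t\in(0,1)$ and use the coarea formula.
\end{proof}

\section{Packing algorithm for weighted trees}\label{s-pack}

The following proposition plays the role of the traveling salesman algorithm in \cite{BLZ}. It represents a tree by nested families of cubes, with a margin of prescribed width at each vertex. The essential point is that the constant does not depend on the height of the tree.

\begin{proposition}\label{p-pack}
Let $\cT$ be a finite or infinite weighted tree with positive weights and $L(\cT)<\infty$. Put $c_m:=2^{m+2}$. To each vertex $v$ we can attach a nonempty finite family $\cC(v)$ of closed cubes in $\RR^m$, each of side length greater than $r(v)$, with the following properties. For $C\in\cC(v)$, let $C^-$ be the concentric closed cube of side length $\side C-r(v)$.
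\begin{enumerate}
\item The only cube attached to the root is $[0,c_mL(\cT)]^m$.
\item If $w$ is a child of $v$, then each cube in $\cC(w)$ lies in $C^-$ for some $C\in\cC(v)$.
\item The cubes attached to the vertices of any one generation, listed with multiplicity, have pairwise disjoint interiors.
\end{enumerate}
\end{proposition}

\subsection{Ladders and regions}
Put $K:=2^m-1$. The regions below are modeled on images of intervals under a dyadic space-filling curve.

\begin{definition}
A \emph{ladder} is a sequence of closed cubes (empty, finite, or infinite) whose side lengths satisfy $\ell_{i+1}\leq\ell_i$ and $\ell_{i+K}\leq\ell_i/2$ whenever these terms are defined. A \emph{region} $\Omega$ is a pair of ladders, all of whose cubes have pairwise disjoint interiors. We write $|\Omega|$ for the total volume of its cubes.
\end{definition}

\begin{lemma}[splitting]\label{l-split}
Let $\Omega$ be a region with $|\Omega|=V_1+V_2$, where $V_1,V_2>0$. There are regions $\Omega_1$ and $\Omega_2$ with $|\Omega_i|=V_i$ such that the cubes of $\Omega_1$ and $\Omega_2$ together have pairwise disjoint interiors and each of them lies in a cube of $\Omega$.
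\end{lemma}

\begin{proof}
First consider a single cube $C$ and a number $\theta\in[0,1]$. Write $\theta=\sum_{i\geq 1}e_i2^{-mi}$ with digits $e_i\in\{0,\dots,K\}$. Divide $C$ into $2^m$ congruent cubes. Put $e_1$ of them on a first list and $K-e_1$ of them on a second list. Repeat inside the one remaining cube with the digit $e_2$, and so on. Each list receives at most $K$ cubes of each side length $2^{-i}\side C$, $i\geq 1$. Thus, the lists are ladders $\mathcal{D}_1$ and $\mathcal{D}_2$ of volumes $\theta|C|$ and $(1-\theta)|C|$, and their cubes have side length at most $\frac12\side C$.

Now let $\Omega=(\mathcal{A},\mathcal{B})$. Either $V_1\leq|\mathcal{A}|$ or $V_2\leq|\mathcal{B}|$, and by symmetry we may assume the former. Write $\mathcal{A}=(C_1,C_2,\dots)$. Choose $j$ and $\theta\in(0,1]$ such that
$$V_1=\theta|C_j|+\sum_{i>j}|C_i|,$$
and divide $C_j$ into $\mathcal{D}_1$ and $\mathcal{D}_2$ as above. Let $\Omega_1$ consist of the ladders $\mathcal{D}_1$ and $(C_i)_{i>j}$. Let $\Omega_2$ consist of $\mathcal{B}$ and the sequence formed by $C_1,\dots,C_{j-1}$ followed by $\mathcal{D}_2$. The last sequence is a ladder, because each cube in $\mathcal{D}_2$ has at most half the side length of each of $C_1,\dots,C_{j-1}$.
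\end{proof}

\begin{lemma}[shrinking]\label{l-shrink}
Let $\Omega$ be a region and let $t\geq 0$. Form $\Omega^t$ by discarding the cubes of side length at most $t$ and replacing each other cube $C$ with the concentric cube of side length $\side C-t$. Then $\Omega^t$ is a region and
$$|\Omega^t|^{1/m}\geq|\Omega|^{1/m}-4Kt.$$
\end{lemma}

\begin{proof}
Since $\ell'\leq\ell/2$ implies $\ell'-t\leq(\ell-t)/2$, ladders remain ladders. In any region, with side lengths $\ell_i$, the two ladder conditions and $m\geq 2$ give
$$\sum_i\ell_i^{m-1}\leq 2K\max_i\ell_i^{m-1}\sum_{j\geq 0}2^{-j(m-1)}\leq 4K\Big(\sum_i\ell_i^m\Big)^p.$$
Apply this to $\Omega^t$. The $C^1$ function $V(t):=|\Omega^t|=\sum_i(\ell_i-t)_+^m$ satisfies $-V'\leq 4mKV^p$. That is, $(V^{1/m})'\geq-4K$ as long as $V>0$.
\end{proof}

\subsection{Proof of Proposition \ref{p-pack}}
We define regions $\Omega(v)$ with $|\Omega(v)|^{1/m}\geq c_mL(v)$, one generation at a time. At the root, use the single cube $[0,c_mL(\cT)]^m$. Suppose that $\Omega(v)$ has been defined. By Lemma \ref{l-shrink}, \eqref{recursion}, and the inequality $4K<c_m$,
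\begin{equation}\label{room}
|\Omega(v)^{r(v)}|^{1/m}>c_m\big(L(v)-r(v)\big)=\Big(\sum_{w\text{ child of }v}(c_mL(w))^m\Big)^{1/m}.
\end{equation}
If $v$ has children, use Lemma \ref{l-split} repeatedly to divide $\Omega(v)^{r(v)}$ into regions $\Omega(w)$ with volumes proportional to $L(w)^m$. By \eqref{room}, these regions are large enough.

Let $\cC(v)$ be the family of cubes in $\Omega(v)$ of side length greater than $r(v)$. It is finite because $r(v)>0$, and it is nonempty by \eqref{room}. The cubes $C^-$ with $C\in\cC(v)$ are exactly the cubes of $\Omega(v)^{r(v)}$. Properties (1) and (2) hold by construction. Property (3) follows from Lemma \ref{l-split} by induction on the generation. \qed

\subsection{From trees to parameterizations}

\begin{corollary}\label{c-tree}
Let $\cT$ be a finite weighted tree whose vertices are labeled by points $x_v$ in a metric space. Suppose that $d(x_w,x_v)\leq r(w)$ whenever $w$ is a child of $v$. Then the set $F$ of labels of terminal vertices satisfies $\lambda_1(F)\leq 2c_mL(\cT)$.
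\end{corollary}

\begin{proof}
Since $L(\cT)$ is continuous in the weights, we may assume that they are positive. Apply Proposition \ref{p-pack}. For each terminal vertex $u$, choose $C\in\cC(u)$ and a point $a_u\in C^-$.

Let $u\neq u'$ be terminal vertices. Let $v$ be their last common ancestor and let $w$ and $w'$ be the children of $v$ that lead to $u$ and $u'$. Let $t$ be the sum of the weights on the path from $u$ to $w$, endpoints included, and define $t'$ similarly. By property (2) and induction along the path, the cube with center $a_u$ and side length $t$ lies in a cube of $\cC(w)$. Likewise, the cube with center $a_{u'}$ and side length $t'$ lies in a cube of $\cC(w')$. By property (3) and the triangle inequality,
$$2|a_u-a_{u'}|\geq t+t'\geq d(x_u,x_v)+d(x_v,x_{u'})\geq d(x_u,x_{u'}).$$
For each $x\in F$, choose a terminal vertex $u$ with label $x$ and put $g(x)=2a_u$.
\end{proof}

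Let $N(E,r)$ be the least number of sets of diameter at most $r$ needed to cover $E$.

\begin{corollary}\label{c-entropy}
For every nonempty bounded metric space $E$,
$$\lambda_1(E)\lesssim\int_0^{\diam E}N(E,r)^{1/m}\,dr.$$
\end{corollary}

\begin{proof}
We may assume that $D:=\diam E>0$. Let $F\subset E$ be finite. For each $j\geq 0$, choose $V_j\subset F$ with $\#V_j\leq N(E,2^{-j}D)$ such that every point of $F$ is within $2^{-j}D$ of $V_j$. Then $V_0$ is a singleton and $V_N=F$ for some $N$. Form a tree with generations $V_0,\dots,V_N$ by joining each point of $V_j$ to a nearest point of $V_{j-1}$. Give weight $2^{1-j}D$ to the vertices in generation $j$. By Lemma \ref{l-dual} and H\"older's inequality, $L(\cT)\leq\sum_j2^{1-j}D\,(\#V_j)^{1/m}$, which is at most a constant times the integral. Apply Corollary \ref{c-tree} and Lemma \ref{l-basic}(1).
\end{proof}

\section{Parameterization of sets on which the Jones function is bounded}\label{s-suff}

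Our next task is to extract a tree from a measure. Neither the measure nor the space is assumed to be doubling. For this reason, we index the point clouds by mass instead of by distance. As in \cite{BLZ}, the clouds need not be nested.

\begin{theorem}\label{t-suff}
Let $\mu$ be a Borel probability measure on a metric space $X$ and let $E\subset X$ be nonempty and bounded. Then
$$\lambda_1(E)\leq C(m)\sup_{y\in E}\int_0^{\diam E}\mu(B(y,r))^{-1/m}\,dr.$$
\end{theorem}

\begin{proof}
Assume that the supremum is finite. By Lemma \ref{l-basic}(1), it is enough to bound $\lambda_1(F)$ for a finite set $F\subset E$ with at least two points. Let $\mu'$ be the image of $\mu$ under a Borel nearest point map $X\rightarrow F$. Then $\mu'(B(y,2r))\geq\mu(B(y,r))$ for all $y\in F$. Thus, at the cost of a factor $2$, we may assume that $X=F$. It remains to show that $\lambda_1(F)\leq C(m)H$, where
$$H:=\max_{y\in F}\int_0^{\diam F}\mu(B(y,r))^{-1/m}\,dr<\infty.$$
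Finiteness of $H$ implies that every point of $F$ has positive mass.

\emph{Radii.} For $j\geq 0$ and $y\in F$, define
$$\tau_j(y):=\min\{r\geq 0:\mu(B(y,r))\geq 9^{-mj}\}.$$
Each $\tau_j$ is $1$-Lipschitz, $\tau_{j+1}\leq\tau_j\leq\diam F$, and $\tau_N\equiv 0$ for some $N$. Since $r<\tau_j(y)$ if and only if $9^j<\mu(B(y,r))^{-1/m}$, we have
\begin{equation}\label{S-bound}
S(y):=\sum_{j\geq 0}9^j\tau_j(y)=\int_0^{\diam F}\sum_{j:\,r<\tau_j(y)}9^j\,dr\leq 2H.
\end{equation}

\emph{Point clouds.} Fix $0\leq j\leq N$. Go through the points of $F$ in order of nondecreasing $\tau_j$. Accept $y$ into $V_j$ unless a point $x$ that was already accepted satisfies $d(x,y)\leq 4\tau_j(y)$. Then:
\begin{enumerate}
\item[(a)] for each $y\in F$, there is $\pi_j(y)\in V_j$ with $d(y,\pi_j(y))\leq 4\tau_j(y)$ and $\tau_j(\pi_j(y))\leq\tau_j(y)$;
\item[(b)] distinct points $x,x'\in V_j$ satisfy $d(x,x')>4\max\{\tau_j(x),\tau_j(x')\}$;
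\item[(c)] if $x\in V_j$ and $z\in B(x,\tau_j(x))$, then $\tau_j(x)\leq 2\tau_j(z)$.
\end{enumerate}
Properties (a) and (b) are immediate. If (c) failed, then $x'=\pi_j(z)$ would be different from $x$ and would satisfy $d(x,x')\leq\tau_j(x)+4\tau_j(z)\leq 3\tau_j(x)$, contrary to (b).

By (b), the balls $B(x,\tau_j(x))$ with $x\in V_j$ are disjoint. Each has mass at least $9^{-mj}$, so $V_0$ is a singleton. Also, $V_N=F$.

\emph{The tree.} Let $\cT$ have vertices $(j,x)$ with $0\leq j\leq N$ and $x\in V_j$. The root has weight $0$. The vertex $(j+1,x)$ has parent $(j,\pi_j(x))$ and weight $d(x,\pi_j(x))$. By Corollary \ref{c-tree}, it suffices to prove that $L(\cT)\leq 360H$.

Let $\nu$ be a probability measure on the terminal vertices, which we identify with $F$. If $v$ belongs to generation $j+1$, then by considering whether or not $\nu(v)\geq 9^{-m(j+1)}$, we see that
$$\nu(v)^p\leq 9^{j+1}\big(\nu(v)+9^{-m(j+1)}\big).$$
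Accordingly, $\sum_v r(v)\nu(v)^p\leq 9(\Sigma_1+\Sigma_2)$, where
$$\Sigma_1:=\sum_{j<N}9^j\sum_{v=(j+1,x)}r(v)\nu(v),\qquad \Sigma_2:=\sum_{j<N}9^j\sum_{v=(j+1,x)}r(v)\,9^{-m(j+1)}.$$

\emph{First estimate.} Fix $y\in F$. Let $(j,y_j)$ be its ancestors, with $y_N=y$, and put $e_j=d(y_{j+1},y_j)$. By (a) and the Lipschitz property of $\tau_j$,
$$e_j\leq 4\tau_j(y_{j+1})\leq 4\tau_j(y)+4\sum_{i>j}e_i.$$
Multiply by $9^j$ and sum. Since $\sum_{j<i}9^j\leq 9^i/8$, we get $\sum_j9^je_j\leq 4S(y)+\frac12\sum_j9^je_j$. Hence $\sum_j9^je_j\leq 16H$ by \eqref{S-bound}. Integrating in $y$ against $\nu$ gives $\Sigma_1\leq 16H$.

\emph{Second estimate.} Let $v=(j+1,x)$ and let $z\in B(x,\tau_{j+1}(x))$. By (a) and (c),
$$r(v)\leq 4\tau_j(x)\leq 4\big(\tau_j(z)+\tau_{j+1}(x)\big)\leq 4\big(\tau_j(z)+2\tau_{j+1}(z)\big)\leq 12\tau_j(z).$$
For fixed $j$, these balls are disjoint and have mass at least $9^{-m(j+1)}$. Therefore, $\Sigma_2\leq 12\int S\,d\mu\leq 24H$.

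By Lemma \ref{l-dual}, $L(\cT)\leq 9(16+24)H=360H$.
\end{proof}

\section{Integrability of the Jones function on H\"older images}\label{s-necc}

The converse estimate is where we need $s>1$. The fact that its right hand side tends to zero with $R$ will be used in \S\ref{s-main}.

\begin{theorem}\label{t-necc}
Let $s>1$, let $A\subset\RR^m$ be nonempty and compact, and let $f$ be an $s$-H\"older map with constant $1$ from $A$ onto a metric space $Y$. Put $\rho(x):=\dist(x,A)$. For every finite Borel measure $\nu$ on $Y$ and every $R>0$,
\begin{equation}\label{necc-goal}
\int_Y\int_0^R\frac{dr}{\nu(B(y,r^s))^{1/m}}\,d\nu(y)\lesssim|\{0<\rho\leq R\}|^{1/m}\,\nu(Y)^p.
\end{equation}
The implicit constant depends only on $m$ and $s$.
\end{theorem}

\begin{proof}
There is a Borel measure $\sigma$ on $A$ whose image under $f$ is $\nu$. Indeed, this is clear if $\nu$ has finite support, and the general case follows by weak-$*$ compactness. For $j\geq 0$ and $y\in\spt\nu$, put
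$$r_j:=8^{-j/s}R,\qquad t_j:=r_j^s,\qquad a_j(y):=r_j\,\nu(B(y,t_j))^{-1/m}.$$
The inner integral in \eqref{necc-goal} is at most $8\sum_j a_j(y)$.

\emph{Reduction to doubling scales.} Define
$$G_j:=\{y\in\spt\nu:\nu(B(y,t_j))\leq 16^m\nu(B(y,t_j/8))\}.$$
We claim that $\nu$-a.e.~$y$ belongs to infinitely many $G_j$. By the differentiation theorem for Radon measures, $\liminf_{r\downarrow 0}r^{-m}\sigma(B(a,r))>0$ at $\sigma$-a.e.~$a$. At such a point,
$$\nu(B(f(a),t_j))\geq\sigma(B(a,r_j))\geq c\,8^{-mj}\quad\text{for all }j,$$
for some $c>0$ independent of $j$. If $f(a)$ belonged to only finitely many $G_j$, the left hand side would be $O(16^{-mj})$. This proves the claim. If $y\in\spt\nu\setminus G_j$, then $a_j(y)\leq\frac12a_{j+1}(y)$. Comparing each term with the next one for which $y\in G_j$, we obtain
\begin{equation}\label{good-scales}
\sum_j a_j(y)\leq 2\sum_j a_j(y)\chi_{G_j}(y)\quad\text{at $\nu$-a.e.~}y.
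\end{equation}

\emph{Bump functions on $Y$.} Fix $j$ and write $r=r_j$ and $t=t_j$. Let $\{y_i\}$ be a maximal subset of $G_j$ with mutual distances greater than $t/4$. It is finite, since $Y$ is compact. The balls $B_i:=B(y_i,t/4)$ cover $G_j$, and $B_i\subset B(y,t)$ for all $y\in B_i$. Hence
\begin{equation}\label{one-scale}
\int_{G_j}a_j\,d\nu\leq r\sum_i\nu(B_i)^p.
\end{equation}
No point lies in more than $16^m$ of the balls $B(y_i,3t/8)$. To see this, consider the indices $i$ of the balls containing a given point, and among them choose $i_0$ to minimize $\nu(B(y_i,t/8))$. The corresponding balls $B(y_i,t/8)$ are disjoint and lie in $B(y_{i_0},t)$. Since $y_{i_0}\in G_j$, there are at most $16^m$ of them.

Let $\phi_i:Y\rightarrow[0,1]$ be an $(8/t)$-Lipschitz function that equals $1$ on $B_i$ and vanishes outside $B(y_i,3t/8)$. By the overlap bound,
\begin{equation}\label{l1-bounds}
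\sum_i\phi_i(y)\lesssim 1\quad\text{and}\quad\sum_i|\phi_i(y)-\phi_i(y')|\lesssim\frac{d(y,y')}{r^s}\quad\text{for all }y,y'\in Y.
\end{equation}

\emph{Extension to $\RR^m$.} Let $(\theta_W)$ be a smooth partition of unity associated to a Whitney decomposition of $\RR^m\setminus A$ (see \cite[Chapter VI]{Stein}), and let $a_W\in A$ be a point nearest to $W$. Then $\sum_W|\nabla\theta_W|\lesssim 1/\rho$, and $|x-a_W|\lesssim\rho(x)$ for $x\in\spt\theta_W$. Define
$$\Phi_i:=\phi_i\circ f\ \text{ on }A,\qquad \Phi_i:=\sum_W\phi_i(f(a_W))\,\theta_W\ \text{ on }\RR^m\setminus A.$$
For $a\in A$ and $x\in\RR^m$, we have $|\Phi_i(x)-\Phi_i(a)|\lesssim|x-a|^s/r^s$. Since $s>1$, the function $\Phi_i$ is differentiable at $a$ with gradient $0$. If $x\notin A$ and $a\in A$ is nearest to $x$, then
$$\nabla\Phi_i(x)=\sum_W\big(\phi_i(f(a_W))-\phi_i(f(a))\big)\nabla\theta_W(x).$$
Thus, \eqref{l1-bounds} gives $\sum_i|\nabla\Phi_i|\lesssim\rho^{s-1}/r^s$ and $\sum_i\Phi_i\lesssim 1$ on $\RR^m$. In particular, each $\Phi_i$ is $C^1$. The functions
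$$u_i:=\Phi_i\cdot\min\{1,(2-2\rho/r)_+\}$$
are Lipschitz, have compact support, and satisfy
$$r\sum_i|\nabla u_i|\lesssim(\rho/r)^{s-1}\chi_{\{0<\rho\leq r\}}\quad\text{a.e.}$$

\emph{Summing over scales.} Since $u_i=1$ on $f^{-1}(B_i)$, we have $\nu(B_i)\leq\sigma(\{u_i\geq 1\})$. By \eqref{one-scale} and Lemma \ref{l-iso},
$$\int_{G_j}a_j\,d\nu\lesssim\int_{\{0<\rho\leq r_j\}}(\rho/r_j)^{s-1}(\cM\sigma)^p\,dx.$$
Because $s>1$, we have $\sum_{j:\,r_j\geq\rho}(\rho/r_j)^{s-1}\lesssim 1$. Hence, by \eqref{good-scales}, the left hand side of \eqref{necc-goal} is at most a constant times $\int_{\{0<\rho\leq R\}}(\cM\sigma)^p\,dx$. Now use \eqref{kolmogorov}.
\end{proof}

\section{Proofs of Theorems \ref{t-tst} and \ref{t-ident}}\label{s-proofs}

\begin{proof}[Proof of Theorem \ref{t-tst}]
Part (1) is Theorem \ref{t-suff} for the metric $d^{1/s}$.

For part (2), we may assume that $R:=(\diam Y)^{1/s}>0$ and $\lambda_s(Y)<\ell<\infty$. Write $Y=f(A)$ as in Lemma \ref{l-basic}(3). Then $R\leq\sqrt{m}\,\ell$, so $|\{\rho\leq R\}|^{1/m}\lesssim\ell$. Put
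$$I(\nu,y):=\int_0^R\nu(B(y,r^s))^{-1/m}\,dr.$$
By Theorem \ref{t-necc}, there is $C=C(m,s)$ such that $\int I(\nu,y)\,d\nu(y)\leq C\ell$ for every probability measure $\nu$ on $Y$. For $y\in Y$, let $\mathcal{K}_y$ be the set of probability measures $\nu$ with $I(\nu,y)\leq C\ell$. This set is weak-$*$ closed, by upper semicontinuity of the mass of a closed ball and Fatou's lemma.

If $\nu$ is supported on a finite set $F$, then the averaged bound shows that $\nu\in\mathcal{K}_y$ for some $y\in F$. The Knaster-Kuratowski-Mazurkiewicz lemma \cite{KKM} states that closed subsets of a simplex, indexed by its vertices, have a common point if each face is covered by the sets indexed by the vertices of that face. Applying it to the simplex of probability measures on a finite subset of $Y$, we find that the sets $\mathcal{K}_y$ have the finite intersection property. By weak-$*$ compactness, some measure belongs to all of them. Therefore, $\gamma_s(Y)\leq C\ell$.
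\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ident}]
Fix $x_0\in X$. The set $\{J_s(\mu,\cdot)<\infty\}$ is the union of the sets
$$E_N:=\{y\in B(x_0,N):J_s(\mu,y)\leq N\},\quad N\geq 1.$$
Suppose that $E_N\neq\emptyset$ and put $\mu_N:=\mu\res B(x_0,N+1)$. For $y\in E_N$, the nonincreasing function $r\mapsto\mu_N(B(y,r^s))^{-1/m}$ has integral at most $N$ over $[0,1]$. Hence its integral over $[0,D]$ is at most $ND$ for all $D\geq 1$. Theorem \ref{t-suff}, applied to the normalization of $\mu_N$ and the metric $d^{1/s}$, gives $\lambda_s(E_N)<\infty$. By Lemma \ref{l-basic}(3), $\overline{E_N}\in\cN_s$. This proves the first assertion.

Now let $s>1$ and $\Gamma\in\cN_s$. After dilating the domain, we may assume that $\Gamma$ is parameterized with H\"older constant $1$. Since $J_s(\mu,\cdot)\leq J_s(\mu\res\Gamma,\cdot)$, Theorem \ref{t-necc} shows that $J_s(\mu,\cdot)\in L^1(\mu\res\Gamma)$. Thus, $\mu\res\{J_s(\mu,\cdot)=\infty\}$ is singular to $\cN_s$. Uniqueness of the decomposition completes the proof.
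\end{proof}

\begin{proof}[Proof of Corollary \ref{c-rect}]
The first assertion is the case $s=1$ of Theorem \ref{t-ident}. A bi-Lipschitz change of metric affects neither $\cN_1$ nor the finiteness of $J_1$. For the second assertion, we may therefore assume that the metric is $d^{1/s}$ with $s>1$ and apply Theorem \ref{t-ident} to $(X,d)$.
\end{proof}

\section{H\"older parameterizations of critical values}\label{s-crit}

In this section, we write $s=k+\alpha$, where $k\geq 1$ is an integer and $0<\alpha\leq 1$. A compactly supported $C^s$ map belongs to $C^{k,\alpha}$, whether or not $s$ is an integer.

\begin{proposition}\label{p-crit}
If $f\in C^{k,\alpha}(\RR^m,\RR^n)$ has compact support, then $\lambda_s(\CV(f))<\infty$.
\end{proposition}

On the set where all derivatives of orders $1,\dots,k$ vanish, $f$ itself is $s$-H\"older. We will divide the rest of the critical set into porous pieces and use Corollary \ref{c-entropy} to reparameterize the image of each piece. The input from real algebraic geometry is the quantitative Sard theorem for polynomials.

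\begin{lemma}[Yomdin \cite{Yomdin}; also see \cite{YC}]\label{l-yomdin}
There is a constant $C(m,k)$ with the following property. If $P$ is a real polynomial of degree at most $k$ on $\RR^m$, $B$ is a ball of radius $r$, and $\delta>0$, then $\{P(x):x\in B,\ |\nabla P(x)|\leq\delta\}$ can be covered by $C(m,k)$ intervals of length $\delta r$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p-crit}]
After translating and rescaling, we may assume that $\spt f\subset(0,1)^m$ and that $D^kf$ is $\alpha$-H\"older with constant $1$. Put $Q_0:=[0,1)^m$ and $Z:=\{x\in Q_0:Df(x)=0\}$, so that $\CV(f)=f(Z)$. Define a continuous function
$$\Lambda(x):=\max_{1\leq i\leq k}|D^if(x)|^{1/(s-i)}.$$
By Taylor's theorem,
\begin{equation}\label{taylor}
|f(z)-f(x)|\lesssim\big(\Lambda(x)+|z-x|\big)^s\quad\text{for all }x,z\in\RR^m.
\end{equation}
Moreover, if $Q$ is a cube of side length $r$ and $P_Q$ is the Taylor polynomial of $f$ of degree $k$ at the center of $Q$, then
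\begin{equation}\label{taylor-Q}
|f-P_Q|\lesssim r^s\quad\text{and}\quad|Df-DP_Q|\lesssim r^{s-1}\quad\text{on }\overline{Q}.
\end{equation}
In particular, $|DP_Q|\lesssim r^{s-1}$ on $Z\cap Q$. Applying Lemma \ref{l-yomdin} to each component of $P_Q$ and using \eqref{taylor-Q}, we obtain
\begin{equation}\label{one-cube}
N(f(Z\cap Q),r^s)\lesssim 1.
\end{equation}

\emph{Steep cubes.} Let $C_0\geq 1$ be a constant to be chosen. Call a half-open dyadic cube $Q\subset Q_0$ \emph{steep} if $\Lambda\geq C_0\side Q$ everywhere on $Q$. Dyadic subcubes of steep cubes are steep.

Let $Q$ be a steep cube with center $x$ and side length $r$, and put $b:=\sup_Q|DP_Q|$. All norms on the polynomials of degree less than $k$ on the unit cube are equivalent. After rescaling, this gives
$$b\gtrsim\max_{1\leq i\leq k}|D^if(x)|\,r^{i-1}\geq C_0^\alpha r^{s-1}\quad\text{and}\quad\sup_Q|D^2P_Q|\lesssim b/r.$$
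By the second estimate, there is an integer $q\geq 1$, depending only on $m$, $n$, and $k$, such that $|DP_Q|\geq b/2$ on some dyadic subcube of $Q$ of side length $2^{-q}r$. By the first estimate and \eqref{taylor-Q}, we can fix $C_0=C_0(m,n,s)$ so large that this subcube misses $Z$.

By iteration, $Z\cap Q$ meets at most $(2^{mq}-1)^i$ dyadic cubes of side length $2^{-qi}r$. Together with \eqref{one-cube}, this yields $\varepsilon=\varepsilon(m,n,s)>0$ such that every steep cube $Q$ satisfies
\begin{equation}\label{subcritical}
N(f(Z\cap Q),t^s)\lesssim(\side Q/t)^{m-\varepsilon}\quad\text{for all }0<t\leq\side Q.
\end{equation}

\emph{Local parameterizations.} Let $\cW$ be the family of maximal steep cubes and let $Z_0:=\{x\in Q_0:\Lambda(x)=0\}$. By continuity of $\Lambda$, the family $\cW$ partitions $Q_0\setminus Z_0$. The cube $Q_0$ is not steep, since $\Lambda(0)=0$. Hence the parent of each $W\in\cW$ contains a point $x_W$ with
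\begin{equation}\label{xW}
\Lambda(x_W)<2C_0\side W.
\end{equation}
Put $Y_W:=f(Z\cap W)$. By \eqref{taylor} and \eqref{xW}, $\diam Y_W\lesssim(\side W)^s$. If $Y_W\neq\emptyset$, then Corollary \ref{c-entropy} for the metric $|y-y'|^{1/s}$ and \eqref{subcritical} give $\lambda_s(Y_W)\lesssim\side W$. After rescaling the domain, we obtain a set $A_W$ inside the cube concentric with $W$ of side length $\frac13\side W$, and a surjection $f_W:A_W\rightarrow Y_W$ that is $s$-H\"older with constant $\lesssim 1$. If $Y_W=\emptyset$, put $A_W=\emptyset$.

\emph{Gluing.} Let $A:=Z_0\cup\bigcup_W A_W$. Define $F:=f$ on $Z_0$ and $F:=f_W$ on $A_W$. Then $F(A)=f(Z)$. By Lemma \ref{l-basic}(2), it remains to check that $F$ is $s$-H\"older.

The required estimate holds on each $A_W$ by construction and on $Z_0$ by \eqref{taylor}. Suppose that $a\in A_W$ and $a'\in A\setminus A_W$. Then $a'\notin W$, so $\side W\leq 3|a-a'|$. Write $F(a)=f(z)$ with $z\in W$. If $a'\in Z_0$, put $z'=a'$. If $a'\in A_{W'}$, then also $\side W'\leq 3|a-a'|$, and we write $F(a')=f(z')$ with $z'\in W'$. In either case,
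$$\Lambda(x_W)+|z-x_W|+|z'-x_W|\lesssim|a-a'|.$$
Two applications of \eqref{taylor} at $x_W$ give $|F(a)-F(a')|=|f(z)-f(z')|\lesssim|a-a'|^s$.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-main}

By Lemma \ref{l-basic}, condition (2) says that $\lambda_s(Y)<\infty$. Since the integrand in \eqref{J-def} is nonincreasing, condition (3) says that $\gamma_s(Y)<\infty$. Thus, (2) and (3) are equivalent by Theorem \ref{t-tst}. We show that (1) and (4) are also equivalent to (2).

Let $\Delta_j$ be the family of half-open dyadic cubes of side length $2^{-j}$ that meet $Y$, and let $\cT=\bigcup_{j\geq 0}\Delta_j$ be the associated tree. With the weights $(\side Q)^{1/s}$, we have $L(\cT)=L_s(Y)$.

\subsection{(1) implies (2)}
Cover $M$ by finitely many compact sets, each inside a coordinate chart. In each chart, multiply $f$ by a smooth cutoff function that equals $1$ near the compact set. This produces finitely many compactly supported $C^s$ maps $f_i:\RR^m\rightarrow\RR^n$ with $\CV(f)\subset\bigcup_i\CV(f_i)$. Apply Proposition \ref{p-crit} and Lemma \ref{l-basic}(4).

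\subsection{(4) implies (2)}
Let $F\subset Y$ be finite. Choose $N$ so that the points of $F$ lie in different cubes of $\Delta_N$, and cut off $\cT$ at generation $N$. Label each cube $Q$ by a point of $Y\cap Q$, using all points of $F$ as labels in generation $N$. The labels of $Q$ and its parent are at most $2\sqrt{n}\side Q$ apart. Corollary \ref{c-tree}, for the metric $|y-y'|^{1/s}$ and a constant multiple of the weights, gives $\lambda_s(F)\lesssim L_s(Y)$. Apply Lemma \ref{l-basic}(1).

\subsection{(2) implies (4)}
We prove a little more than (4). The extra room will give continuity of the top order derivatives in \S\ref{ss:construction}.

\begin{lemma}\label{l-room}
If $\lambda_s(Y)<\infty$, then there are numbers $1\leq\omega_0\leq\omega_1\leq\cdots$ with $\omega_j\rightarrow\infty$ such that $L(\cT)<\infty$ for the weights
\begin{equation}\label{new-weights}
r(Q):=\omega_j2^{-j/s},\quad Q\in\Delta_j.
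\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be a probability measure on $Y$ and fix $j\geq 0$. For $Q\in\Delta_j$, let $3Q$ be the union of $Q$ and the adjacent dyadic cubes of the same size. Call $Q$ \emph{light} if $\nu(3Q)>4\cdot 27^n\nu(Q)$. A light cube has a neighbor $Q'$ with $\nu(Q')\geq 4\cdot 9^n\nu(Q)$. Since $p\geq 1/2$, it follows that $\nu(Q)^p\leq\frac12 3^{-n}\nu(Q')^p$. Each $Q'$ has fewer than $3^n$ neighbors, so the light cubes contribute at most half of the finite sum $\sum_{Q\in\Delta_j}\nu(Q)^p$. If $Q$ is not light, then $\nu(B(y,2^{-j}))\lesssim\nu(Q)$ for all $y\in Q$. Therefore,
$$2^{-j/s}\sum_{Q\in\Delta_j}\nu(Q)^p\lesssim\int_Y\frac{2^{-j/s}\,d\nu(y)}{\nu(B(y,2^{-j}))^{1/m}}\lesssim\int_Y\int_{2^{-(j+1)/s}}^{2^{-j/s}}\frac{dr}{\nu(B(y,r^s))^{1/m}}\,d\nu(y).$$
Parameterize $Y$ as in Lemma \ref{l-basic}(3). By Theorem \ref{t-necc},
$$\varepsilon_N:=\sup_\nu\sum_{j\geq N}2^{-j/s}\sum_{Q\in\Delta_j}\nu(Q)^p\lesssim|\{0<\rho\leq 2^{-N/s}\}|^{1/m}.$$
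The sets on the right are bounded and decrease to the empty set. Hence $\varepsilon_0<\infty$ and $\varepsilon_N\rightarrow 0$. Choose $N_1<N_2<\cdots$ with $\varepsilon_{N_i}\leq 2^{-i}$ and put $\omega_j:=1+\#\{i:N_i\leq j\}$. Then $\sum_{Q\in\cT}r(Q)\nu(Q)^p\leq\varepsilon_0+1$ for every $\nu$. Every probability measure on the finite set $\Delta_N$ is induced by one on $Y$. Thus, Lemma \ref{l-dual} gives $L(\cT)\leq\varepsilon_0+1$.
\end{proof}

\subsection{(2) implies (1)}\label{ss:construction}
We construct a $C^s$ map $f:\RR^m\rightarrow\RR^n$ that is constant outside a cube and satisfies $\CV(f)=Y$. This is enough, because we can identify $\RR^m$ with an open subset of $M$ and extend $f$ by its constant value. Give $\cT$ the weights \eqref{new-weights}, let $\cC(Q)$ be the families from Proposition \ref{p-pack}, and choose points $y_Q\in Y\cap Q$.

\emph{Bump functions.} Fix a $C^\infty$ function $\eta$ on $\RR$ with $\eta=0$ on $(-\infty,0]$, $\eta=1$ on $[\frac12,\infty)$, and $\eta'>0$ on $(0,\frac12)$. For $C=\prod_i[a_i,b_i]\in\cC(Q)$, define
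$$\psi_C(x):=\prod_{i=1}^m\eta\Big(\frac{x_i-a_i}{r(Q)}\Big)\,\eta\Big(\frac{b_i-x_i}{r(Q)}\Big).$$
Then $\psi_C=1$ on $C^-$ and $\psi_C=0$ outside the interior of $C$. All derivatives of $\psi_C$ vanish outside the open collar $U_C:=(\operatorname{int}C)\setminus C^-$. Since $b_i-a_i>r(Q)$, the two factors involving $x_i$ vary on disjoint intervals. Hence $\nabla\psi_C\neq 0$ throughout $U_C$. By Proposition \ref{p-pack}(2) and (3), the collars of all cubes in all generations are pairwise disjoint.

For $Q\in\Delta_j$ with $j\geq 1$, let $Q^\uparrow$ be the parent of $Q$, and put $h_C:=(y_Q-y_{Q^\uparrow})\psi_C$ for $C\in\cC(Q)$. Define
\begin{equation}\label{f-def}
f:=y_{[0,1)^n}+\sum_{j=1}^\infty\ \sum_{Q\in\Delta_j}\ \sum_{C\in\cC(Q)}h_C.
\end{equation}

\emph{Smoothness.} The $j$-th term of \eqref{f-def} is a finite sum of smooth functions and has supremum norm $\lesssim 2^{-j}$. Thus, the series converges uniformly. For $C\in\cC(Q)$ with $Q\in\Delta_j$,
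$$|D^ih_C|\lesssim 2^{-j}r(Q)^{-i}=\omega_j^{-s}\,r(Q)^{s-i}\quad\text{for }1\leq i\leq\lfloor s\rfloor+1.$$
Since $r(Q)\leq L(\cT)$, the derivatives of $h_C$ of orders $1,\dots,\lfloor s\rfloor$ are $\lesssim_{L(\cT)}\omega_j^{-s}$. If $s$ is not an integer, then interpolating between the last two orders shows that the $(s-\lfloor s\rfloor)$-H\"older constant of $D^{\lfloor s\rfloor}h_C$ is $\lesssim\omega_j^{-s}$.

Because the collars are disjoint, at most two of the functions $h_C$ have a nonzero derivative at one of two given points. Hence the same bounds hold, up to a factor $2$, for any finite sum of distinct $h_C$ from generations $j$ and later. As $\omega_j\rightarrow\infty$, the series converges in $C^s$. In particular, $f\in C^s$ and we may differentiate term by term.

\emph{Every critical value belongs to $Y$.} Outside the interior of the root cube, $f=y_{[0,1)^n}$. Let $x$ lie in the interior of the root cube. The cubes whose interiors contain $x$ form a finite or infinite chain $C_0\supset C_1\supset\cdots$, where $C_j\in\cC(Q_j)$, $Q_{j+1}$ is a child of $Q_j$, and $C_{j+1}\subset C_j^-$. Thus, $\psi_{C_j}(x)=1$ unless $C_j$ is the last cube of the chain, and \eqref{f-def} telescopes.

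If the chain is infinite, then $f(x)=\lim_j y_{Q_j}\in Y$. If it ends at $C_j$, and either $j=0$ or $x\in C_j^-$, then $f(x)=y_{Q_j}\in Y$. In the remaining case, $j\geq 1$ and $x\in U_{C_j}$, so
$$f(x)=y_{Q_{j-1}}+(y_{Q_j}-y_{Q_{j-1}})\psi_{C_j}(x),\qquad Df(x)=(y_{Q_j}-y_{Q_{j-1}})\otimes\nabla\psi_{C_j}(x).$$
Here $Df(x)=0$ forces $y_{Q_j}=y_{Q_{j-1}}$, and again $f(x)\in Y$.

\emph{Every point of $Y$ is a critical value.} Let $Q\in\cT$, let $C\in\cC(Q)$, and let $x\in\partial C^-$. The chain of $x$ ends at $C$, and $x$ lies in no collar. Hence $f(x)=y_Q$ and $Df(x)=0$. The points $y_Q$ are dense in $Y$, and $\CV(f)$ is compact because $f$ is constant outside a cube. Therefore, $\CV(f)=Y$. This completes the proof of Theorem \ref{t-main}. \qed

\section{Cantor sets at the critical dimension}\label{s-examples}

Conditions (1)--(3) of Theorem \ref{t-main} are invariant under similarities, so they are equivalent for every nonempty compact subset of $\RR^n$.

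\begin{proof}[Proof of Corollary \ref{c-cantor}]
(1) Let $Y$ be the Cantor set, and let $\nu$ give mass $2^{-j}$ to each interval of generation $j$. If $y\in Y$ and $\ell_{j+1}\leq t\leq\ell_j$, then $2^{-j-1}\leq\nu(B(y,t))\leq 3\cdot 2^{-j}$. Since $\ell_{j+1}<\ell_j/2$,
$$J_s(\nu,y)\sim\sum_j2^{j/m}\big(\ell_j^{1/s}-\ell_{j+1}^{1/s}\big)\sim\sum_j2^{j/m}\ell_j^{1/s}\quad\text{for all }y\in Y.$$
If the series converges, then condition (3) of Theorem \ref{t-main} holds. If it diverges, then condition (2) fails by Theorem \ref{t-necc}.

(2) Let $Y$ be the Cantor set with $\ell_j:=(2^{-j}(j+1)^{-2})^{s/m}$. The series in (1) is $\sum_j(j+1)^{-2/m}=\infty$, so $Y$ is not the set of critical values of a $C^s$ function on $M$. The set $Y$ is null. For each $j\geq 0$, it has $2^j$ gaps of length $g_j:=\ell_j-2\ell_{j+1}$. Since $s>m$, we have $g_j\sim\ell_j$, and therefore $\sum_j2^jg_j^{m/s}<\infty$.

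Now rearrange the gaps by generation. That is, put
$$P_j:=\{2^{j+1}\ell_{j+1}+ig_j:0\leq i\leq 2^j\},\qquad Y':=\{0\}\cup\bigcup_{j\geq 0}P_j.$$
The progression $P_j$ runs from $2^{j+1}\ell_{j+1}$ to $2^j\ell_j$. Hence $Y'$ is a compact null set with the same gap lengths as $Y$. The $t$-neighborhoods of $Y$ and $Y'$ both have measure $2t+\sum_I\min\{|I|,2t\}$, so $N(Y,t)\sim N(Y',t)$ for all $t>0$.

Consider the finite measure $\mu:=\delta_0+\sum_jg_j^{m/s}\sum_{y\in P_j}\delta_y$. Clearly $J_s(\mu,0)\leq 1$. Let $y\in P_j$. If $t\geq y$, then $\mu(B(y,t))\geq 1$. If $t<y$, then $t\lesssim 2^jg_j$, and counting points of $P_j$ gives $\mu(B(y,t))\gtrsim g_j^{m/s}\max\{1,t/g_j\}$. Substituting $r=g_j^{1/s}u$ and using $s>m$, we conclude that
$$J_s(\mu,y)\lesssim 1+\int_0^\infty\min\{1,u^{-s/m}\}\,du\lesssim 1.$$
After normalizing $\mu$, we see that $Y'$ satisfies condition (3) of Theorem \ref{t-main}.
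\end{proof}

\begin{remark}\label{r-sharp}
A similar example shows that the density condition in Corollary \ref{c-rect} is sharp in $\RR^{m+1}$. Fix $a\geq 0$ and define $\ell_j$ by $\ell_j^m=2^{-(m+1)j}(j+1)^{-a}$. Starting from the unit cube, replace each cube of side length $\ell_j$ by its $2^{m+1}$ corner cubes of side length $\ell_{j+1}$. The natural probability measure $\mu$ on the limit set $X$ satisfies
$$\mu(B(y,r))\sim_a r^m\log(1/r)^a\quad\text{for all }y\in X\text{ and }0<r<1/2.$$
Since $\ell_{j+1}/\ell_j\leq 2^{-(m+1)/m}<1/2$, the distance between two points of $X$ is comparable to the side length of the smallest cube of the construction that contains both. Thus, $X$ is bi-Lipschitz equivalent to an ultrametric space and is a snowflake. The intersection of $X$ with a Lipschitz image of a compact subset of $\RR^m$ is again such an image. By Corollary \ref{c-rect}, the measure $\mu$ on $\RR^{m+1}$ is $m$-rectifiable when $a>m$ and purely $m$-unrectifiable when $a\leq m$.
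\end{remark}

\end{document}
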